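\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Brk}{Brk}

\begin{document}

\title[Singular Quartic and Quintic Hypersurfaces]{Rational Points on Singular Quartic and Quintic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction for geometrically integral quartic hypersurfaces of large dimension over number fields, outside one explicit family in which the conclusion can fail. No condition is placed on the singular locus. In particular, the conjecture holds for all such quartics with finitely many projective automorphisms. We also treat quintic hypersurfaces, and varieties cut out by quadrics and cubics.
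\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$. For a geometrically integral variety $V$ over $k$, write $V_{\sm}$ for its smooth locus and $V^c$ for a smooth projective model. We shall study two properties of $V$.
\begin{itemize}
\item[(W)] The set $V_{\sm}(k)$ is dense in $\prod_v V_{\sm}(k_v)$ for the product topology, where $v$ runs over all places of $k$.
\item[(CT)] The variety $V^c$ is geometrically rationally connected, and $V^c(k)$ is dense in the Brauer--Manin set of $V^c$.
\end{itemize}
Thus (W) combines the smooth Hasse principle with weak approximation. Both properties are stable birational invariants of $V$ (see \cite[Chapter 13]{CTS21}). We call $V$ rationally connected if $V^c$ is geometrically so. Colliot-Th\'el\`ene \cite{CT03} conjectures that every rationally connected variety has (CT).

Let $X\subset\PP^{n-1}_k$ be a geometrically integral hypersurface, defined by a form $F$ of degree $d$. Quadrics have (W), by the Hasse--Minkowski theorem and projection from a smooth point. Swarbrick Jones \cite{SJ} proved (W) for every non-conical cubic with $n\ge19$. These results hold whatever the singularities of $X$, as do those of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS} on non-conical intersections of two quadrics in at least nine variables.

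For $d\ge4$ the general theorems depend on the dimension $\sigma$ of the affine variety $\nabla F=0$. Work of Birch \cite{Bi62} and Skinner \cite{Ski} (see also \cite{FM}) gives (W) when $n-\sigma>(d-1)2^d$. For quartics over $\QQ$, the smooth Hasse principle was obtained for $n-\sigma\ge41$ by Browning and Heath-Brown \cite{BHB09}, and for $n-\sigma\ge30$ by Marmon and Vishe \cite{MV}. Diao and Wurzinger \cite{DW} have recently reached $n-\sigma\ge2^{d+1}-3$, which is $29$ for quartics and $61$ for quintics. Schmidt \cite{Sch} assumes instead that the $h$-invariant is large, but this is equivalent to a lower bound on $n-\sigma$, up to constants \cite{BL}. None of these theorems applies when the singular locus has small codimension, however large $n$ may be.

Our purpose is to remove the condition on $\sigma$. For an integer $N$, let $\nu_N(F)$ be the least $b\ge0$ such that $F$ is a polynomial in $N$ linear forms and $b$ quadratic forms, everything being defined over $k$. Put $\nu_N(F)=\infty$ if there is no such $b$. If $n>N$ and $X$ is not a cone, then $\nu_N(F)\ge1$.

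\begin{theorem}\label{t4}
There is an absolute constant $N$ such that the following hold for every geometrically integral quartic hypersurface $X:F=0$ over a number field $k$.
\begin{enumerate}
\item[(i)] If $\nu_N(F)\ge2$, then $X$ has \textup{(CT)}.
\item[(ii)] If $\nu_N(F)\ge3$, then $X$ has \textup{(W)}.
\item[(iii)] If $\nu_N(F)\ge5$ and $F$ is indefinite at every real place, then $X_{\sm}(k)\ne\emptyset$.
\end{enumerate}
\end{theorem}

The forms omitted from (i) are $\alpha Q^2+cQ+f$, where $\alpha\in k$, $Q$ is quadratic, and $c,f$ involve only $N$ variables. These have many symmetries, and we obtain the following.

\begin{corollary}
Let $X\subset\PP^{n-1}_k$ be a geometrically integral quartic hypersurface with $n\ge N+2$. If $X$ has finitely many projective automorphisms over $\bar k$, for instance if it is stable in the sense of geometric invariant theory, then $X$ has \textup{(CT)}.
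\end{corollary}

\begin{theorem}\label{t5}
There is an absolute constant $N$ such that the following hold for every geometrically integral quintic hypersurface $X:F=0$ over a number field $k$.
\begin{enumerate}
\item[(i)] If $\nu_N(F)\ge1$, then $X_{\sm}(k)\ne\emptyset$.
\item[(ii)] If $\nu_N(F)\ge3$, then $X$ has \textup{(CT)}.
\item[(iii)] If $\nu_N(F)\ge4$, then $X$ has \textup{(W)}.
\end{enumerate}
\end{theorem}

There is also a result in arbitrary codimension.

\begin{theorem}\label{tsys}
For $d\ge2$ and $r\ge1$ there is a constant $N(d,r)$ with the following property. Let $X\subset\PP^{n-1}_k$ be a geometrically integral variety which is the set of common zeros of $r$ forms over $k$ of degree at most $d$. Suppose that no non-zero form vanishing on $X$ is a polynomial in $N(d,r)$ forms of degree at most $d/2$. Then $X$ has \textup{(W)}, and $X_{\sm}(k_v)\ne\emptyset$ for every finite place $v$.
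\end{theorem}

When $X$ is cut out by quadrics and cubics, the hypothesis says only that no non-zero form in $N(3,r)$ variables vanishes on $X$, in any system of coordinates. All our constants are effectively computable, but they are very large.

The thresholds $2$, $3$ and $5$ in Theorem \ref{t4} are sharp. Take $k=\QQ$, and let $Q_1,\dots,Q_4$ be hyperbolic quadratic forms of large rank, in sets of variables disjoint from each other and from the $x_i$. Consider
\begin{gather}
Q_1^2=x_1^4+x_2^4,\label{e1}\\
Q_1^2+Q_2^2=(3x_2^2-x_1^2)(x_1^2-2x_2^2),\label{e2}\\
Q_1^2+Q_2^2+Q_3^2=7Q_4^2.\label{e3}
\end{gather}
Here $\nu_N=1,2,4$ respectively. Indeed, on any subspace of $x_1=x_2=0$ of codimension at most $N$, the critical loci of these forms have codimension $1,2,4$. By Fermat, every rational point of \eqref{e1} has $x_1x_2=0$. Moving the real component of a smooth rational point therefore gives a point of the Brauer--Manin set which cannot be approximated. The hypersurface \eqref{e2} is stably birational to Iskovskikh's counterexample to the Hasse principle \cite{Isk}. Finally, \eqref{e3} has no smooth $2$-adic point.

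We do not settle the conjecture for the rationally connected quartics with $\nu_N\le1$. Among them are the hypersurfaces $Q_1^2=f(x_1,x_2,x_3)$ with $f$ non-singular, so this would require the conjecture for all del Pezzo surfaces of degree $2$. Nor do we prove (CT) for quintics with $\nu_N\le2$. The case $\nu_N=2$ already leads to conic bundles with seven degenerate fibres.

\section{Structure of the Proof}

We write the equations of $X$ as polynomials in a bounded number of forms whose common level sets are all accessible to the circle method. Decompositions of this type go back to Schmidt \cite{Sch}, and are central to the work of Cook and Magyar \cite{CM} and of Ananyan and Hochster \cite{AH}. The arithmetic of $X$ is then governed by a variety of bounded dimension, which in degrees $4$ and $5$ is rational or fibred in quadrics in all the cases we need. For cubic hypersurfaces, the circle method at large rank and a quadric fibration at small rank were combined in \cite{SJ}, and Lemma \ref{det} below comes from that paper.

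\begin{lemma}\label{main1}
For $d\ge2$ and $r\ge1$ there is a constant $N(d,r)$ with the following property. Let $X\subset\PP^{n-1}_k$ be a geometrically integral variety which is the set of common zeros of forms $F_1,\dots,F_r$ over $k$ of degree at most $d$. Then there are forms $g_1,\dots,g_m$ over $k$, with $m\le N(d,r)$ and degrees $1\le d_i\le d$, such that the morphism
\[
\varphi=(g_1,\dots,g_m):\A^n\to\A^m
\]
is surjective and $F_j=G_j(g_1,\dots,g_m)$, where $G_j$ is weighted homogeneous for the weights $d_i$. The reduced variety $Z\subset\A^m$ defined by the $G_j$ is geometrically integral, and:
\begin{enumerate}
\item[(a)] if $Z$ has \textup{(W)}, then so does $X$;
\item[(b)] if $Z$ has \textup{(CT)}, then so does $X$;
\item[(c)] if $v$ is finite and $Z_{\sm}(k_v)\ne\emptyset$, then $X_{\sm}(k_v)\ne\emptyset$.
\end{enumerate}
\end{lemma}

Now let $G$ be a geometrically irreducible weighted homogeneous polynomial over $k$, and let $Z$ be the affine hypersurface $G=0$. Put $b(G)=\infty$ if $G$ involves a variable of weight at least $3$. Otherwise, let $b(G)$ be the least number of variables of weight $2$ occurring in $G$ after a $k$-linear change of those variables.

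We shall often use the following remark. If $G$ has degree exactly one in some variable, then solving for that variable shows that $Z$ is $k$-rational. It then has (W) and (CT), and has smooth points over every $k_v$. In weighted degrees $4$ and $5$, this happens whenever $b(G)=\infty$.

\begin{lemma}\label{main2}
Let $G$ have weighted degree $4$. If $b(G)\ge2$, then $Z$ has \textup{(CT)}. If $b(G)\ge3$, then $Z$ has \textup{(W)}. If $b(G)\ge5$, then $Z_{\sm}(k_v)\ne\emptyset$ for every finite $v$.
\end{lemma}

\begin{lemma}\label{main3}
Let $G$ have weighted degree $5$. If $b(G)\ge3$, then $Z$ has \textup{(CT)}. If $b(G)\ge4$, then $Z$ has \textup{(W)}.
\end{lemma}

The results of the introduction follow quickly from these three lemmas.

\begin{proof}[Proof of Theorems \ref{t4} and \ref{t5}]
Take $N\ge\max\{3,N(4,1),N(5,1)\}$, and write $F=G(g_1,\dots,g_m)$ as in Lemma \ref{main1}. The $g_i$ are algebraically independent, so a factorisation of $G$ over $\bar k$ would give one of $F$. Thus $G$ is geometrically irreducible. Clearly $b(G)\ge\nu_N(F)$, and all the assertions about (W) and (CT) follow.

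If $F$ is indefinite at a real place $v$, then $X_{\sm}(k_v)\ne\emptyset$. To see this, join two general points at which $F$ has opposite signs by a line, which meets $X$ transversally. Theorem \ref{t4}(iii) now follows from (W), Lemma \ref{main1}(c) and Lemma \ref{main2}.

The same argument proves Theorem \ref{t5}(i) when $Z$ is $k$-rational, since a quintic form is indefinite. Otherwise $G$ has degree one in no variable, and so
\[
F=\sum_i L_i\,q_i(Q)+2\sum_j c_j(L)Q_j+f(L).
\]
Here $L_i$ and $Q_j$ are the linear and quadratic forms among $g_1,\dots,g_m$, the forms $q_i,c_j,f$ have degrees $2,3,5$, and some $q_i$ is non-zero. Since $\varphi$ is surjective, this $q_i(Q)$ does not vanish identically on the linear space $L=0$. Choose a $k$-point $y$ of that space with $q_i(Q(y))\ne0$. Then $F(y)=0$, while
\[
\nabla F(y)=\sum_i q_i(Q(y))\nabla L_i\ne0,
\]
because the $L_i$ are linearly independent.
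\end{proof}

\begin{proof}[Proof of the Corollary]
Suppose that $F$ is a polynomial in linear forms $L_1,\dots,L_N$ and one quadratic form $Q$, with bilinear form $B$. Choose independent vectors $e,e'$ on which all the $L_i$ vanish, and put
\[
\xi(y)=B(e,y)e'-B(e',y)e.
\]
If this map is zero, then $B(e,\cdot)=0$, and we take instead $\xi(y)=\lambda(y)e$ for any non-zero linear form $\lambda$. In either case $L_i(\xi y)=0$ and $B(y,\xi y)=0$, so $\exp(t\xi)$ preserves $F$. Since $\xi$ has rank $1$ or $2$, it is not scalar, and $X$ has a positive-dimensional group of projective automorphisms. This contradiction shows that $\nu_N(F)\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsys}]
Apply Lemma \ref{main1}, and let $x=(x_1,\dots,x_a)$ be the variables of weight at most $d/2$. The ideal of $Z$ is weighted homogeneous, so by hypothesis it contains no non-zero polynomial in $x$. Thus $Z\to\A^a$ is dominant. Each $G_j$ has total degree at most one in the remaining variables, so the generic fibre is an affine space over $k(x)$. Hence $Z$ is $k$-rational, and (a) and (c) apply.
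\end{proof}

\section{Proof of Lemma \ref{main1}}

The \emph{Birch rank} $\Brk(g)$ of a form $g$ is the codimension of the locus $\nabla g=0$ in affine space. The empty set has infinite codimension, so non-zero linear forms have infinite Birch rank. A zero of a system of $m$ polynomials is \emph{non-singular} if the Jacobian matrix has rank $m$ there. Let $\mathfrak o$ be the ring of integers of $k$. We quote three results.

\begin{lemma}\label{quoted}
There are constants $C(d)$, $\beta(d,m)$ and $\gamma(d,m)$, independent of the field, with the following properties.
\begin{enumerate}
\item[(i)] A form $g$ over a number field, with $2\le\deg g\le d$, is a sum of at most $C(d)\Brk(g)$ products of two forms of smaller degree over the same field.
\item[(ii)] Over $\CC$ or any finite extension of any $\QQ_p$, any $m$ forms of positive degree at most $d$ in more than $\beta(d,m)$ variables have a non-trivial common zero.
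\item[(iii)] Let $P_1,\dots,P_m\in\mathfrak o[y_1,\dots,y_s]$ have degree at most $d$ and leading forms $H_1,\dots,H_m$. Suppose that $s\ge\gamma(d,m)$ and that, for each degree $e$ which occurs, the Jacobian matrix of the $H_i$ of degree $e$ has independent rows outside a set of codimension at least $\gamma(d,m)$. Let $\mathfrak n\subset\mathfrak o$ be a non-zero ideal such that the $P_i$ have a non-singular zero in $(\mathfrak n\mathfrak o_v)^s$ for every finite $v$. Let $\mathcal B$ be a neighbourhood of a point of $\prod_{v\mid\infty}k_v^s$ whose components are non-singular zeros of the $H_i$. Then the $P_i$ have a common zero in $\mathfrak n^s\cap T\mathcal B$ for all large real $T$.
\end{enumerate}
\end{lemma}

Part (i) is due to Baily and Lampert \cite[Theorem 1.4]{BL}. Part (ii) is Brauer's theorem \cite{Bra}, together with Birch's bound for diagonal forms \cite{Bi64}, which is uniform in the field. Part (iii) follows from the asymptotic formula of Frei and Madritsch \cite[Theorem 1.1]{FM}, which extends \cite{BHB17} to number fields. The numerical hypothesis of that theorem holds once the codimensions are large in terms of $d$ and $m$. The non-singular local zeros make the singular series and singular integral positive in the usual way.

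Put
\[
R(m)=\max\{\beta(d,m)+1,\ \gamma(d,m),\ dm+2\}.
\]
For a system $\varphi=(g_1,\dots,g_m)$ of forms of degrees $1\le d_i\le d$, let $\Sigma\subset\A^n$ be the locus where the Jacobian matrix has rank less than $m$. It is stable under scaling. Call $\varphi$ \emph{regular} if $\Sigma$ has codimension at least $R(m)$.

\begin{lemma}\label{regularise}
Any $r$ forms of positive degree at most $d$ over $k$ lie in the $k$-algebra generated by a regular system of at most $N(d,r)$ forms over $k$.
\end{lemma}

\begin{proof}
Put $\rho(m)=R(m)+m$. Call $g_1,\dots,g_m$ \emph{good} if every non-trivial $\bar k$-linear combination of members of the same degree has Birch rank at least $\rho(m)$.

We first show that a good system is regular. The set $\Sigma$ is the union, over $\lambda\in\PP^{m-1}$, of the critical loci of the polynomials $h=\sum\lambda_ig_i$. Let $h^*$ be the leading form of $h$. If $h^*$ is linear, then $h$ has no critical point. Otherwise the points at infinity of the critical locus of $h$ satisfy $\nabla h^*=0$, so that locus has dimension at most $n-\Brk(h^*)\le n-\rho(m)$. Hence $\Sigma$ has codimension at least $\rho(m)-(m-1)>R(m)$.

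Now start with the given forms, and suppose that the current system is not good. Then some non-trivial combination $h$ of members of one degree has $\Brk(h)<\rho(m)$. We descend to $k$ by an argument attributed to Polishchuk in \cite[Section 2]{BL}. The Galois conjugates of the coefficient vector of $h$ span a space defined over $k$. A non-zero $k$-vector in this space gives a form $g$ which is a linear combination of at most $m$ conjugates of $h$. Birch rank is subadditive, so $\Brk(g)<m\rho(m)$.

Remove from the system one member which occurs in $g$ with non-zero coefficient. If $g\ne0$, then $\deg g\ge2$, and we add the at most $2C(d)m\rho(m)$ forms of smaller degree given by Lemma \ref{quoted}(i). The algebra generated by the new system contains the old one.

Let $m_e$ be the number of members of degree $e$. Each step decreases $(m_d,\dots,m_1)$ lexicographically, and the new value of $m$ is bounded in terms of $d$ and the old value. The sequences of vectors obeying these two rules and starting with $m\le r$ form a finitely branching tree with no infinite branch. This tree is finite, and the bound $N(d,r)$ can be read off from it.
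\end{proof}

\begin{lemma}\label{fibres}
Let $\varphi$ be a regular system over $k$, and write $W_z=\varphi^{-1}(z)\setminus\Sigma$.
\begin{enumerate}
\item[(i)] If $v$ is finite and $z\in k_v^m$, then $W_z(k_v)\ne\emptyset$.
\item[(ii)] The morphism $\A^n\setminus\Sigma\to\A^m$ is smooth and surjective, and its fibres are geometrically integral and rationally connected.
\item[(iii)] If $z\in k^m$, then $W_z$ has \textup{(W)}.
\end{enumerate}
\end{lemma}

\begin{proof}
If all the $g_i$ are linear, the fibres are affine spaces and the lemma is clear. Otherwise $0\in\Sigma$, so that $n\ge R$, where $R=R(m)$.

(i) A general subspace of $k_v^n$ of dimension $R$ meets $\Sigma$ only at the origin. By Lemma \ref{quoted}(ii) it contains a non-trivial zero of $\varphi$, which must be non-singular. The implicit function theorem shows that $\varphi(k_v^n\setminus\Sigma)$ contains a neighbourhood of $0$. This image is stable under $(z_i)\mapsto(\lambda^{d_i}z_i)$ for $\lambda\in k_v^*$, so it is all of $k_v^m$.

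(ii) Smoothness is clear, and the argument for (i), applied over $\CC$, gives surjectivity. For a geometric point $z$, define $Y\subset\PP^n$ by
\begin{equation}\label{homog}
H_i(y,t)=g_i(y)-z_it^{d_i}=0\qquad(1\le i\le m).
\end{equation}
The Jacobian matrix of the $H_i$ has rank $m$ outside $\Sigma'=\{(y:t):y\in\Sigma\}$, and $\dim\Sigma'\le n-R$. Two distinct components of $Y$ would meet in a subset of $\Sigma'$ of dimension at least $n-2m>n-R$. Hence $Y$ is irreducible, and its smooth open subset $W_z$ is integral.

A general linear space $\Lambda\subset\PP^n$ of dimension $dm+1$ misses $\Sigma'$. By Bertini's theorem, $Y\cap\Lambda$ is then a smooth Fano complete intersection of positive dimension, so it is rationally connected \cite[V.2.13]{Kol}. The triples $(p,p',\Lambda)$ with $p\ne p'$ in $Y\cap\Lambda$ form an irreducible variety. It follows that two general points of $Y$ lie on such a section, and $W_z$ is rationally connected.

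(iii) Suppose we are given points of $W_z(k_v)$ for all $v$, and a finite set $S$ of places containing the infinite ones. Scale the $H_i$ to have coefficients in $\mathfrak o$. Represent the given points by non-singular zeros $w_v\in k_v^{n+1}$ of \eqref{homog}, integral when $v$ is finite. For a large integer $\ell$, let $\mathfrak n=\prod\mathfrak p_v^{\ell}$, the product being over the finite $v\in S$. Choose $a\in\mathfrak o^{n+1}$ with $a\equiv w_v\pmod{\mathfrak p_v^{\ell}}$ for these $v$.

The polynomials $P_i(w)=H_i(a+w)$ have leading forms $H_i$, whose Jacobian matrix has rank $m$ outside $\Sigma\times\A^1$. For every finite $v$ they have the non-singular zero $w_v-a\in(\mathfrak n\mathfrak o_v)^{n+1}$. Apply Lemma \ref{quoted}(iii) with a small neighbourhood $\mathcal B$ of $(w_v)_{v\mid\infty}$ and with $T$ large. We obtain a zero $a+w$ of the $H_i$ which is close to $w_v$ at the finite places of $S$, and for which $T^{-1}(a+w)$ is close to $w_v$ at the infinite places. The corresponding point of $Y(k)$ approximates the given points at all $v\in S$. In particular it lies in the open set $W_z$.
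\end{proof}

We can now prove Lemma \ref{main1}. Apply Lemma \ref{regularise} to $F_1,\dots,F_r$. The resulting $\varphi$ is surjective, so the $g_i$ are algebraically independent, and the $G_j$ are unique and weighted homogeneous. The affine cone over $X$ is $\varphi^{-1}(Z)$ as a set. Its image $Z$ is therefore geometrically integral. Put
\[
X^\circ=\varphi^{-1}(Z_{\sm})\setminus\Sigma.
\]
Then $X^\circ\to Z_{\sm}$ is smooth and surjective, with fibres $W_z$. So $X^\circ$ is a smooth dense open subset of the cone, and is birational to $X\times\A^1$. It suffices to prove (a), (b) and (c) for $X^\circ$. Part (c) is immediate from Lemma \ref{fibres}(i).

For (a), take points $y_v\in X^\circ(k_v)$ for all $v$, and a finite set $S$ containing the infinite places. By (W) for $Z$, there is $z\in Z_{\sm}(k)$ as close as we wish to $\varphi(y_v)$ for $v\in S$. By smoothness, $W_z$ has a $k_v$-point close to $y_v$ for each $v\in S$. It has points at all other places by Lemma \ref{fibres}(i). Lemma \ref{fibres}(iii) now gives a point of $W_z(k)$ close to $y_v$ for $v\in S$.

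For (b), choose smooth projective compactifications $X'\supset X^\circ$ and $Z'\supset Z_{\sm}$ such that $\varphi$ extends to a morphism $X'\to Z'$. The base and the general fibre are rationally connected, so $X'$ is too, by Graber, Harris and Starr \cite{GHS}. Hence $\Br X'$ is finite modulo constants, and the Brauer--Manin set of $X'$ is open. It is therefore enough to approximate those of its points $(y_v)$ which have $y_v\in X^\circ(k_v)$ for all $v$. By functoriality, $(\varphi(y_v))$ lies in the Brauer--Manin set of $Z'$. So (CT) for $Z$ supplies $z\in Z_{\sm}(k)$ close to $\varphi(y_v)$ for $v\in S$, and we finish as in (a). This proves Lemma \ref{main1}.

\section{Proof of Lemma \ref{main2}}

We need three versions of the fibration method, all of which are known. The first is Hasse's classical argument.

\begin{lemma}\label{hasse}
Let $U\subset\A^a_k$ be a non-empty open set, and let $b\ge3$. Let $V\subset U\times\A^b$ be given by $q_x(u)=h(x)$, where $q_x$ is a family of non-degenerate quadratic forms over $U$, and $h$ is an invertible function on $U$. Suppose there is a finite set $S_0$ of places such that $V_x(k_v)\ne\emptyset$ for all $x\in U(k)$ and $v\notin S_0$. Then $V$ has \textup{(W)} and \textup{(CT)}.
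\end{lemma}

\begin{proof}
Given points $(x_v,u_v)\in V(k_v)$ and a finite set $S\supset S_0$, choose $x\in U(k)$ close to $x_v$ for $v\in S$. The smooth quadric $V_x$ has points near $u_v$ for $v\in S$, and has points at all other places. Quadrics have (W), so $V$ has (W). It is rationally connected by \cite{GHS}, and (CT) follows.
\end{proof}

A scheme over a field is \emph{split} if it contains a non-empty geometrically integral open subscheme. The \emph{rank} of a fibration over $\PP^1_k$ is the sum of the degrees of the closed points with non-split fibre. The next statement is contained in a theorem of Harpaz, Wei and Wittenberg \cite[Theorem 1.3]{HWW}. The cases we use go back to Harari \cite{Har} and to Colliot-Th\'el\`ene and Skorobogatov \cite{CTS00}.

\begin{lemma}\label{hww}
Let $Y$ be a smooth projective irreducible variety over $k$, and let $Y\to\PP^1_k$ be a dominant morphism with rationally connected geometric generic fibre. Suppose that all but finitely many fibres over $k$-points have \textup{(CT)}. Suppose also that the rank is at most $2$, or that it is $3$ and each non-split fibre $Y_P$ becomes split over a quadratic extension of $k(P)$. Then $Y$ has \textup{(CT)}.
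\end{lemma}

Induction on the dimension of the base, as in \cite{Har}, gives the following.

\begin{lemma}\label{lines}
Let $U\subset\A^a_k$ be a non-empty open set, with $a\ge1$. Let $V\to U$ be a smooth surjective quasi-projective morphism with geometrically integral, rationally connected fibres. Suppose that the restriction $V_L$ has \textup{(CT)} for every affine $k$-line $L$ meeting $U$. Then $V$ has \textup{(CT)}.
\end{lemma}

\begin{proof}
The case $a=1$ is the hypothesis, so let $a\ge2$. Take a non-zero polynomial $D$ vanishing on $\A^a\setminus U$. Choose coordinates so that the leading form of $D$ is non-zero at $(1,0,\dots,0)$. Then $U$ meets the hyperplane $x_a=c$ for every $c\in\bar k$. Hence every fibre of $x_a:V\to\A^1$ is smooth and geometrically integral, and is rationally connected by \cite{GHS}. By induction, the fibres over $k$-points have (CT).

Extend $x_a$ to a morphism $Y\to\PP^1$ on a smooth projective compactification of $V$. Each fibre over $\A^1$ contains the corresponding fibre of $V$ as an open subscheme, and so is split. The rank is at most $1$, and Lemma \ref{hww} applies.
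\end{proof}

We turn to Lemma \ref{main2}. We may assume that $b=b(G)$ is finite, with $b\ge2$. Variables which do not occur in $G$ only multiply $Z$ by an affine space. We may therefore write
\[
G=q(u_1,\dots,u_b)+\sum_{j=1}^b c_j(x)u_j+f_0(x),
\]
where $x=(x_1,\dots,x_a)$, the forms $q$ and $c_j$ are quadratic, and $f_0$ is quartic. If $q$ is degenerate, a linear change of the $u_j$ removes $u_b$ from $q$. By the minimality of $b$, the variable $u_b$ still occurs in $G$. It does so with degree one, and $Z$ is $k$-rational. So we assume that $q$ is non-degenerate. After completing the square, we have
\[
Z:\ q(u)=f(x),
\]
where $f$ is a quartic form, possibly zero.

\textbf{Case 1:} $b\ge3$. If $f=0$, then $Z$ is stably birational to a smooth projective quadric of positive dimension, and has (W) and (CT). Otherwise let $U=\{f\ne0\}$. The form $q$ is isotropic over $k_v$ for all $v$ outside a finite set $S_0$, and at these places it represents every element of $k_v$. Lemma \ref{hasse} gives (W) and (CT). If $b\ge5$, then $q$ has a non-trivial zero $u$ over $k_v$ for every finite $v$, and $(0,u)$ is a smooth point of $Z$.

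\textbf{Case 2:} $b=2$. Here $f\ne0$, since $G$ is geometrically irreducible. Over $U=\{f\ne0\}$, the variety $Z$ is a family of smooth conics. Its restriction to a line meeting $U$ is birational to a surface
\[
u_1^2-\delta u_2^2=P(t),
\]
with $\delta\in k^*$ and $P$ non-zero of degree at most $4$. After absorbing square factors into $u_1$ and $u_2$, we may take $P$ separable. If $\delta$ is a square, the surface is $k$-rational. If $\deg P\le2$, it is a geometrically integral quadric. Otherwise it is a Ch\^atelet surface, which has (CT) by \cite[Theorem 8.11]{CSS}. Lemma \ref{lines} shows that $Z$ has (CT), and Lemma \ref{main2} is proved.

\section{Proof of Lemma \ref{main3}}

As before we may assume that $b=b(G)$ is finite, now with $b\ge3$. We write
\[
G=u^{T}A(x)u+2c(x)^{T}u+f(x),\qquad A(x)=\sum_{i=1}^a x_iM_i,
\]
where the $M_i$ are symmetric $b\times b$ matrices over $k$, the vector $c$ consists of cubic forms, and $f$ is quintic. Put $q_i(u)=u^TM_iu$. Suppose that the $q_i$ have a non-trivial common zero in $k^b$, and take it as the last basis vector. By the minimality of $b$, the polynomial $G$ then has degree exactly one in $u_b$, so $Z$ is $k$-rational. We therefore assume that there is no such zero, and use the following result of Swarbrick Jones \cite[Section 4]{SJ}. A short proof is included.

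\begin{lemma}\label{det}
If the $q_i$ have no non-trivial common zero in $k^b$, then $\det A(x)$ is not identically zero.
\end{lemma}

\begin{proof}
Let $\rho$ be the generic rank of $A$, attained at $x_0\in k^a$, and suppose that $\rho<b$. Choose a basis $e_1,\dots,e_b$ of $k^b$ in which $A(x_0)$ is diagonal, with entries $\lambda_1,\dots,\lambda_\rho,0,\dots,0$. For each $i$, the leading minor of order $\rho+1$ of $A(x_0)+sM_i$ vanishes identically in $s$. Its coefficient of $s$ is $\lambda_1\cdots\lambda_\rho\,q_i(e_{\rho+1})$. So $e_{\rho+1}$ is a common zero, which is a contradiction.
\end{proof}

Since $G$ is irreducible and involves $u$, it does not divide $\det A(x)$. Thus $\det A\ne0$ defines a dense open subset of $Z$. On replacing $u$ by $u-A^{-1}c$, this subset becomes
\begin{equation}\label{bundle}
u^TA(x)u=h(x),\qquad\det A(x)\ne0,
\end{equation}
where $h=c^TA^{-1}c-f$.

\textbf{Case 1:} $h=0$. If the $q_i$ are all multiples of one form $q$, then $q$ has rank $b\ge3$, and $Z$ is stably birational to the smooth projective quadric $q=0$. Otherwise the $q_i$ have no common quadratic factor. They have no common linear factor over $k$ either, as this would give a common zero. Hence $\sum x_iq_i(u)$ is irreducible over $k$. It has degree one in some $x_i$, so $Z$ is $k$-rational. In both cases $Z$ has (W) and (CT).

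From now on $h\ne0$. Let $U\subset\A^a$ be the set where $\det A$ and $h$ are non-zero, and let $V\to U$ be the family of smooth quadrics \eqref{bundle}.

\textbf{Case 2:} $b\ge4$. At a finite place, a non-degenerate quadratic form of rank at least $4$ represents every non-zero element. Lemma \ref{hasse}, with $S_0$ the set of infinite places, gives (W) and (CT).

\textbf{Case 3:} $b=3$. By Lemma \ref{lines}, it is enough to prove (CT) for $V_L$, where $L$ is a $k$-line meeting $U$. In terms of a parameter $t$ on $L$ we have $A=A_0+tA_1$ and $h\in k(t)^*$. Choose a smooth projective model $Y\to\PP^1$ of $V_L$ whose generic fibre is the quadric surface
\begin{equation}\label{surface}
u^T(A_0+tA_1)u=h(t)w^2.
\end{equation}
All but finitely many fibres are smooth quadrics, and those over $k$-points have (CT). We shall see that the zeros and poles of $h$ play no part in bounding the rank.

We use a criterion of Skorobogatov \cite[Section 1]{Sko}. Let $\OO$ be the local ring of $\PP^1$ at a closed point $P$. Let $\OO'$ be a discrete valuation ring dominating $\OO$, with ramification index one and residue field $\kappa$. Suppose that \eqref{surface} has a point over the fraction field of $\OO'$. By properness this extends to an $\OO'$-point of $Y$, with centre $y\in Y_P$, say. A uniformiser of $\OO$ remains one in $\OO'$, so it does not lie in $\mathfrak m_y^2$. As $Y$ is regular, $Y_P$ is smooth at $y$. Thus $Y_P$ has a smooth $\kappa$-point, and is split over $\kappa$. If $k(P)$ is algebraically closed in $\kappa$, then the component through $y$ is geometrically integral, and $Y_P$ itself is split.

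Consider the binary cubic form
\[
D(s,t)=\det(sA_0+tA_1),
\]
which is non-zero because $L$ meets $U$. Suppose that $D$ does not vanish at $P$. Then the matrix $A_0+tA_1$, divided by $t$ if $P=\infty$, is invertible over $\OO$. So the conic $w=0$ in \eqref{surface} has a smooth model over $\OO$. Take for $\OO'$ the local ring of this model at the generic point of its special fibre. Then $\kappa$ is the function field of a smooth conic over $k(P)$, and so $Y_P$ is split. Hence the rank of $Y\to\PP^1$ is at most $\deg D=3$.

Finally, let $P$ be arbitrary, and diagonalise $A_0+tA_1$ over $k(t)$. Two of the three coefficients have valuations of the same parity at $P$. So \eqref{surface} has a point over $k(t)(\sqrt\varepsilon)$ for some unit $\varepsilon$ of $\OO$. This extension is unramified at $P$, with residue degree at most $2$. By the criterion, $Y_P$ is split over an extension of $k(P)$ of degree at most $2$.

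Lemma \ref{hww} now shows that $Y$ has (CT). This completes the proof of Lemma \ref{main3}.

\begin{small}
\begin{thebibliography}{99}

\bibitem{AH} T. Ananyan and M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, \emph{J. Amer. Math. Soc.} \textbf{33} (2020), 291--309.

\bibitem{BL} B. Baily and A. Lampert, Strength is bounded linearly by Birch rank, arXiv:2410.00248.

\bibitem{Bi62} B. J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. London Ser. A} \textbf{265} (1962), 245--263.

\bibitem{Bi64} B. J. Birch, Diagonal equations over $p$-adic fields, \emph{Acta Arith.} \textbf{9} (1964), 291--300.

\bibitem{Bra} R. Brauer, A note on systems of homogeneous algebraic equations, \emph{Bull. Amer. Math. Soc.} \textbf{51} (1945), 749--755.

\bibitem{BHB09} T. D. Browning and D. R. Heath-Brown, Rational points on quartic hypersurfaces, \emph{J. reine angew. Math.} \textbf{629} (2009), 37--88.

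\bibitem{BHB17} T. D. Browning and D. R. Heath-Brown, Forms in many variables and differing degrees, \emph{J. Eur. Math. Soc.} \textbf{19} (2017), 357--394.

\bibitem{CT03} J.-L. Colliot-Th\'el\`ene, Points rationnels sur les fibrations, in \emph{Higher dimensional varieties and rational points (Budapest, 2001)}, Springer, 2003, 171--221.

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Intersections of two quadrics and Ch\^atelet surfaces I, II, \emph{J. reine angew. Math.} \textbf{373} (1987), 37--107; \textbf{374} (1987), 72--168.

\bibitem{CTS00} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, Descent on fibrations over $\PP^1_k$ revisited, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{128} (2000), 383--393.

\bibitem{CTS21} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{CM} B. Cook and \'A. Magyar, Diophantine equations in the primes, \emph{Invent. Math.} \textbf{198} (2014), 701--737.

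\bibitem{DW} Y. Diao and L. Wurzinger, Forms and polynomial covers in many variables, arXiv:2611.33114.

\bibitem{FM} C. Frei and M. Madritsch, Forms of differing degrees over number fields, \emph{Mathematika} \textbf{63} (2017), 92--123.

\bibitem{GHS} T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, \emph{J. Amer. Math. Soc.} \textbf{16} (2003), 57--67.

\bibitem{Har} D. Harari, M\'ethode des fibrations et obstruction de Manin, \emph{Duke Math. J.} \textbf{75} (1994), 221--260.

\bibitem{HWW} Y. Harpaz, D. Wei and O. Wittenberg, Rational points on fibrations with few non-split fibres, \emph{J. reine angew. Math.} \textbf{791} (2022), 89--133.

\bibitem{Isk} V. A. Iskovskikh, A counterexample to the Hasse principle for systems of two quadratic forms in five variables, \emph{Mat. Zametki} \textbf{10} (1971), 253--257.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

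\bibitem{MV} O. Marmon and P. Vishe, On the Hasse principle for quartic hypersurfaces, \emph{Duke Math. J.} \textbf{168} (2019), 2727--2799.

\bibitem{Sch} W. M. Schmidt, The density of integer points on homogeneous varieties, \emph{Acta Math.} \textbf{154} (1985), 243--296.

\bibitem{Ski} C. M. Skinner, Forms over number fields and weak approximation, \emph{Compositio Math.} \textbf{106} (1997), 11--29.

\bibitem{Sko} A. N. Skorobogatov, Descent on fibrations over the projective line, \emph{Amer. J. Math.} \textbf{118} (1996), 905--923.

\bibitem{SJ} M. Swarbrick Jones, Weak approximation for cubic hypersurfaces of large dimension, arXiv:1111.4082.

\end{thebibliography}
\end{small}

\end{document}
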